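# Torsion homotopy classes and maps with small 3-dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge3$, a class in $\pi_m(S^n)$ has representatives of arbitrarily small $n$-dilation if and only if it is torsion. In particular, every map $S^m\to S^3$ with $m\geq4$ is homotopic to maps of arbitrarily small 3-dilation. We also show that, for each $n\ge 3$, all but finitely many members of any periodic family in $\pi_*(S^n)$ have representatives of arbitrarily small 3-dilation.

## 1. Introduction

The $k$-dilation of a $C^1$ map $f$ is $\sup|\Lambda^k df|$. Gromov [Gro] asked when a map between unit spheres with small $k$-dilation must be null-homotopic. Following Guth [G1], let $V_k\pi_m(S^n)$ be the subgroup of classes that have representatives of arbitrarily small $k$-dilation.

### Previous results

The strongest results known to me are the following.

* For $m\ge2$, $V_2\pi_m(S^n)=0$ (Gromov [Gro], Tsui–Wang [TW]). A class with non-zero degree or Hopf invariant does not lie in $V_n$ (Gromov; see [G1, §2]).
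* The main theorem of [G1] says that, for each $n\ge2$, $V_3\pi_m(S^n)\ne0$ for infinitely many $m$. Guth shows that iterated suspensions from $S^2$ lie in $V_3$ when $m>3(n-2)$, and exhibits non-zero ones with $m-n\equiv1\pmod 8$. For $n\geq3$, all suspensions from $S^2$ have order at most two.
* For $m>n$, every suspension lies in $V_n\pi_m(S^n)$. Consequently $V_4\pi_7(S^4)$ is the torsion subgroup [G1, G2].
* Guth's h-principle [G2] says that $V_k\pi_m(S^n)=\pi_m(S^n)$ if $m>n$ and $k>(m+1)/2$. This is sharp for classes detected by Steenrod squares. For $k=n$ it covers $m\le2n-2$, and for $k=3$ it covers $m\le4$.
* Certain suspensions have Lipschitz [WY], and even $C^1$ [GHP], representatives of rank less than $n$.

Guth [G1, §4] leaves open whether a generator of $\pi_6(S^3)=\mathbb Z/12$ lies in $V_3$.

### New results

**Theorem A.** *For every $n\ge3$ and every $m$, the group $V_n\pi_m(S^n)$ is the torsion subgroup of $\pi_m(S^n)$. In particular,*
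$$V_3\pi_m(S^3)=\pi_m(S^3)\qquad\text{for all } m\ge4 .$$

Since $\pi_m(S^3)\neq0$ for all $m\ge3$ (see [IMW]), non-trivial maps $S^m\to S^3$ with arbitrarily small 3-dilation exist exactly when $m\ge4$.

The second theorem concerns 3-dilation for every target sphere. Call a based map of CW complexes *cohomologically trivial* if it is zero on reduced cohomology with every coefficient group.

**Theorem B.** *Let $n\ge3$, $s\ge1$ and $d\geq 2$. Let $Y$ be a finite based CW complex of dimension at most $d$, and let $g:\Sigma^sY\to S^n$ be a based map.*

1. *Suppose $g\simeq g_0\circ u_1\circ\dots\circ u_{d-2}$ with each $u_i$ cohomologically trivial. Then $g\circ\Sigma^sc\in V_3\pi_{l+s}(S^n)$ for every $c\in\pi_l(Y)$ with $l>2s$.*
2. *Let $g$ be arbitrary and let $c\in\pi_l(Y)$. Let $v:\Sigma^eY\to Y$ be any based map with $e\ge1$, with iterates $v^t:\Sigma^{te}Y\to Y$. Then*
$$g\circ\Sigma^s(v^t\circ\Sigma^{te}c)\in V_3\pi_{l+s+te}(S^n)\quad\text{for all sufficiently large } t.$$

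Guth's 3-dilation construction is the case $Y=S^2$, $g=\mathrm{id}$ of (1). Part (2) applies to periodic families at every prime and every chromatic height. At height one it gives the following strengthening of his main theorem.

**Corollary C.** *Fix $n\ge3$ and a prime $p$. For all sufficiently large $m$, the group $V_3\pi_m(S^n)$ contains a subgroup isomorphic to the $p$-primary $v_1$-periodic group $v_1^{-1}\pi_m(S^n;p)$. In particular:*

1. *For odd $p$, the group $V_3\pi_m(S^n)$ contains an element of order $p^{\lfloor (n-1)/2\rfloor}$ for infinitely many $m$.*
2. *$V_3\pi_m(S^n)\ne0$ for all large $m$ with $m-n\equiv2,3\pmod4$.*
3. *If $n=4$ or $n\equiv3,5\pmod 8$, then $V_3\pi_m(S^n)\ne0$ for all large $m$.*

For odd $n$, the order in (1) is the largest order of any $p$-primary element of $\pi_*(S^n)$ [CMN, N]. We do not determine $V_3\pi_m(S^n)$ completely when $n\ge4$.

### Method

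As in [G2], a map has zero $n$-dilation wherever it lands in the $(n-1)$-skeleton of a fine subdivision of $S^n$. The main new tool, Proposition 6, says that we may collapse this skeleton and work in the resulting wedge of small spheres. The loss is a constant independent of the subdivision.

In the wedge, Hilton's theorem reduces Theorem A to two cases. One follows by induction on $m$. The other follows by a rescaling argument in the spirit of Kaufman [K] and Wenger–Young [WY].

Theorem B is proved independently in §6. It combines a simplicial resolution of $S^n$ by wedges of 2-spheres with Guth's anisotropic rescaling.

## 2. Piecewise linear preliminaries

Fix $n\ge3$ and put $I=[0,1]$. In §§2–5, polyhedra are compact and embedded in Euclidean space. Maps between them are piecewise linear (PL) unless stated otherwise. We use relative PL approximation freely.

The letter $\sigma$ always denotes a PL map from the standard $n$-simplex to a polyhedron, and $|\sigma|$ is its $n$-volume counted with multiplicity. Inequalities involving $\sigma$ are asserted for all $\sigma$, and can be checked after subdividing it. Let $\operatorname{Dil}f<\infty$ be the least $\lambda$ such that $|f\sigma|\le\lambda|\sigma|$.

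Write $\mathbf S^m=\partial I^{m+1}$. For a simply connected polyhedron $X$ and $a\in\pi_m(X)$, put
$$\|a\|=\inf\{\operatorname{Dil}f:\ f:\mathbf S^m\to X\text{ represents }a\}<\infty .$$

**Lemma 1.**

(a) *$\|a_1+\dots+a_M\|\le C M^{n/m}\max_i\|a_i\|$, with $C=C(m,n)$. The classes with $\|a\|=0$ form a subgroup, and they have based representatives of arbitrarily small dilation.*

(b) *If $a\in\pi_m(\mathbf S^n)$ and $\|a\|=0$, then $a\in V_n\pi_m(S^n)$.*

*Proof.* (a) Given $f:\mathbf S^m\to X$, define a map on $I^m$ as follows. On the concentric cube of half the size, use $f$ composed with a fixed degree-one map that collapses the boundary. On the surrounding shell, run along a path to the base point; this part has rank at most one. The result has dilation at most $C\operatorname{Dil}f$.

Place $M$ such maps in disjoint cubes of side comparable to $M^{-1/m}$ in one face of $\mathbf S^m$. This gives the inequality, using based maps. Reflection gives $\|-a\|=\|a\|$.

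(b) By the construction in (a), we may start with a PL map $f:\mathbb R^m\to\mathbf S^n$ of small dilation that is constant outside $I^m$. We must smooth it.

Choose finitely many hyperplanes $\ell_i=0$ such that $f$ is affine on each closed cell of their arrangement. Let $\psi=\delta\sum|\ell_i|$ with $\delta>0$ small. The proximal map $P=(\mathrm{id}+\partial\psi)^{-1}$ of this convex function is 1-Lipschitz and lies within $O(\delta)$ of the identity.

We claim that $P$ maps a neighbourhood of any point $x$ into one closed cell. On each relatively open cell $c$, the subdifferential $\partial\psi$ is a fixed polytope $N_c$, and $N_c\subset\partial\psi(y)$ for $y\in\bar c$. The sets $\bar c+N_c$ are closed and finite in number. So if $x'$ is close enough to $x$ and $P(x')\in c$, then $x\in\bar c+N_c$. Hence $v:=x-P(x)$ lies in $N_c$. Thus $P(x')$ lies in the convex set $\{y:v\in\partial\psi(y)\}$. On that set $\psi$ is affine, so no $\ell_i$ changes sign. This proves the claim.

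Let $\Phi$ be a mollification of $P$ at a sufficiently small scale. It is 1-Lipschitz and close to the identity. On a large ball, it still maps small neighbourhoods into single closed cells, by compactness and convexity. Therefore $f\Phi$ is smooth as a map to $\mathbb R^{n+1}$, is constant outside a fixed ball, represents $a$, and has $n$-dilation at most $\operatorname{Dil}f$. Project radially to the round $S^n$, and transfer the domain to $S^m$ by a fixed chart. ∎

We shall repeatedly use the following **composition rule**. Let $\mu_0,\mu_1,\mu_2$ be functions of simplices. If
$$\mu_1(f\sigma)\le A\mu_2(\sigma)+\varepsilon|\sigma|\quad\text{and}\quad \mu_0(f'\sigma)\le A'\mu_1(\sigma)+\varepsilon'|\sigma|,$$
then
$$\mu_0(f'f\sigma)\le AA'\mu_2(\sigma)+(A'\varepsilon+\varepsilon'\operatorname{Dil}f)\,|\sigma|. \tag{1}$$
If such maps exist for all $\varepsilon,\varepsilon'>0$, the error in (1) can be made arbitrarily small by choosing first $f$ and then $f'$.

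## 3. A retraction lemma

Let $D=I^n$, with base point $*=0\in\partial D$. For any product with $D$, let $\pi$ denote the projection to $D$.

**Lemma 2.** *Let $\Delta$ be a PL ball of dimension $l\ge2$. For every $\varepsilon>0$ there is a retraction*
$$r:\Delta\times D\to(\partial\Delta\times D)\cup(\Delta\times *)$$
*such that $|\pi r\sigma|\le9|\pi\sigma|+\varepsilon|\sigma|$.*

*Proof.* Since $\varepsilon$ is arbitrary, we may take $\Delta=I^l$. We will cut $D$ into thin slabs and collapse each slab over a small cube in $\Delta$, after first widening its preimage there.

**Step 1: auxiliary functions.** Let $b$ be a large integer and put $M=b^l$. Choose disjoint closed cubes $B_1^+,\dots,B_M^+\subset\operatorname{int}\Delta$ of side $1/(2b)$. Let $B_i^-\subset B_i\subset B_i^+$ be the concentric cubes of sides $1/(8b)$ and $1/(4b)$. Choose PL functions $\Delta\to[0,1]$ as follows:

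* for $1\le i\le M$, $\chi_i$ equals $1$ on $B_i$ and $0$ outside $B_i^+$;
* $\chi_0$ equals $1$ on every $B_i$ and vanishes exactly on $\partial\Delta$;
* $\alpha$ equals $0$ on every $B_i^-$, equals $1$ outside $\bigcup B_i$, and is $16b$-Lipschitz.

For $j\in\mathbb Z$ put $J_j=[(j-1)/M,\,j/M]$. Let $\tau:\mathbb R\to\mathbb R$ collapse the outer thirds of each $J_j$ to its endpoints and stretch the middle third linearly over $J_j$.

For $1\le i\le M$, let $\theta_i$ send $0,\frac13,\frac23,1$ to $0,\frac{i-1}M,\frac iM,1$. Extend it linearly between these points, and by $\theta_i(z+1)=\theta_i(z)+1$.

For $\theta\in\{\tau,\theta_1,\dots,\theta_M\}$ and $s\in I$, put
$$\theta^{[s]}(z)=\max\big(z-s,\ \min(\theta(z),z+s)\big).$$
This is PL in $(s,z)$, lies between $z$ and $\theta(z)$, and has $z$-slope in $[0,3]$. Also $\theta^{[0]}=\mathrm{id}$ and $\theta^{[1]}=\theta$.

Let $\beta:\mathbb R\to[0,1]$ be PL and 1-periodic, equal to $0$ on $[\frac49,\frac59]$ and to $1$ on $[-\frac13,\frac13]$. For $u\in\Delta$ and $z\in\mathbb R$, define
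$$\xi(u,z)=\begin{cases}\theta_i^{[\chi_i(u)]}(z)&u\in B_i^+,\\ z&u\notin\bigcup B_i^+,\end{cases}$$
$$\zeta(u,z)=\tau^{[\chi_0(u)]}(\xi(u,z)),\qquad \phi(u,z)=\max(\alpha(u),\beta(z)).$$

These functions have three properties.

(i) We have $0\le\partial_z\zeta\le9$, $\zeta(u,0)=0$ and $\zeta(u,z+1)=\zeta(u,z)+1$.

(ii) Where $\phi<1$, we have $u\in\operatorname{int}B_i$ for some $i$, and $z\in(\frac13,\frac23)+\mathbb Z$. There $\zeta=\tau\theta_i(z)$, so $d_u\zeta=0$ and $\partial_z\zeta\le9/M$.

(iii) If $u\in B_i^-$ and $\zeta(u,z)\in\operatorname{int}J_j$ with $j\equiv i\pmod M$, then $z\in(\frac49,\frac59)+\mathbb Z$. Hence $\phi(u,z)=0$.

**Step 2: the $D$-component.** Write points of $D$ as $(t,z,y)\in I\times I\times I^{n-2}$. For a large integer $\nu$, define $h:\Delta\times D\to D$ by
$$h(u,t,z,y)=\big(\min(t,\phi(u,\nu z)),\ \nu^{-1}\zeta(u,\nu z),\ y\big).$$
Then $h=\pi$ on $(\partial\Delta\times D)\cup(\Delta\times*)$.

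Let $\omega=dt\wedge dz\wedge dy$ be the volume form of $D$. On a top-dimensional affine piece where the minimum equals $t$,
$$h^*\omega=(\partial_z\zeta)\,\pi^*\omega+\nu^{-1}\,dt\wedge d_u\zeta\wedge dy .$$
By periodicity, $|d_u\zeta|$ is bounded independently of $\nu$.

In the interior of any other top-dimensional piece we have $\phi<1$. There (ii) gives
$$h^*\omega=(\partial_z\zeta)\,d_u\phi\wedge dz\wedge dy,\qquad |h^*\omega|\le \frac9M\cdot16b=144\,b^{1-l}.$$
Since $l\ge2$, we can choose first $b$ and then $\nu$ so that
$$|h\sigma|\le9|\pi\sigma|+\varepsilon|\sigma|. \tag{2}$$

**Step 3: the $\Delta$-component.** Let
$$G=\{t=0\}\cup\{\nu Mz\in\mathbb Z\}\subset D .$$
This is a contractible $(n-1)$-dimensional polyhedron containing $*$. Its complement is the union of the slabs
$$U_j=\{t>0,\ \nu z\in\operatorname{int}J_j\},\qquad 1\le j\le\nu M.$$
Let $A_j$ be the closure of $h^{-1}(U_j)$. It is a subpolyhedron of $\Delta\times D$.

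The map $\tau^{[s]}$ preserves each $J_j$, and is constant within distance $\min(s,1/(3M))$ of each endpoint. So on $A_j$, the number $\xi(u,\nu z)$ lies in $J_j$ at distance at least $\min(\chi_0(u),1/(3M))$ from its endpoints. It follows that, over $\operatorname{int}\Delta$, the sets $A_j$ are pairwise disjoint and miss $\Delta\times*$. By (iii), $A_j$ also misses $\operatorname{int}B_i^-\times D$, where $i\equiv j\pmod M$.

Define $\psi$ on $A_j$ by applying to $u$ a retraction $\Delta\setminus\operatorname{int}B_i^-\to\partial\Delta$. Define $\psi=u$ on $(\partial\Delta\times D)\cup(\Delta\times*)$. These definitions overlap only over $\partial\Delta$, where they agree. As $\Delta$ is convex, they extend to a map $\psi:\Delta\times D\to\Delta$.

The map $(\psi,h)$ fixes $(\partial\Delta\times D)\cup(\Delta\times*)$ and has image in $(\partial\Delta\times D)\cup(\Delta\times G)$. Since $G$ is contractible, there is a retraction
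$$\Delta\times G\to(\partial\Delta\times G)\cup(\Delta\times*).$$
Extend it by the identity on $\partial\Delta\times D$, and let $r$ be its composite with $(\psi,h)$. The maps $\pi r$ and $h$ differ only where both take values in $G$. Hence $|\pi r\sigma|=|h\sigma|$, and (2) finishes the proof. ∎

**Corollary 3.** *Let $P$ be a finite simplicial complex of dimension at most $d$, and let $Q$ be a subcomplex containing its 1-skeleton. For every $\varepsilon>0$ there is a retraction $r:P\times D\to(Q\times D)\cup(P\times*)$ with*
$$|\pi r\sigma|\le9^d|\pi\sigma|+\varepsilon|\sigma| .$$

*Proof.* For $l=d,d-1,\dots,2$ in turn, apply Lemma 2 simultaneously to all $l$-simplices not in $Q$. Compose the resulting retractions using (1). ∎

## 4. Comparison with a wedge of spheres

A *tubed polyhedron* is a polyhedron
$$E=F\cup\bigsqcup_{i=1}^N(P_i\times D),\qquad F\cap(P_i\times D)=P_i\times\partial D,$$
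where $F$ is a simply connected subpolyhedron and each $P_i$ is non-empty and connected. Then $E$ is also simply connected. We call the sets $P_i\times D$ *tubes*, and identify $P_i$ with $P_i\times*\subset F$.

We say that $E$ has *depth $c$* if every pair $(F,P_i)$ is $c$-connected. Every tubed polyhedron has depth 1.

For a simplex $\sigma$ in $E$, let $\mu_E(\sigma)$ be the volume, with multiplicity, of the projection to $D$ of the part of $\sigma$ that lies in the tubes. It vanishes on simplices in $F$.

Let $W_N$ be the wedge of $N$ isometric copies of $\mathbf S^n$, joined at a bottom vertex. Let $D_1,\dots,D_N$ be their top faces, each identified with $D$. The closure $O$ of the complement of these faces is contractible.

Let $q_E:E\to W_N$ project $P_i\times D$ to $D_i$ and map $F$ into $O$. Its composite with the homotopy equivalence $W_N\to W_N/O$ involves no choices, so its homotopy class is well defined.

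The next construction is modelled on Gray's relative James construction [Gra]. Corollary 3 supplies the volume control.

**Lemma 4.** *Suppose $E$ has depth $c\ge1$ and $\dim F\le d$. Then there is a tubed polyhedron $E'$ with $N$ tubes, of depth $c+1$, with $\dim F'\le d+n$. There is also a homotopy equivalence $\rho:E'\to E$ with $q_E\rho\simeq q_{E'}$. For every $\varepsilon>0$, the map $\rho$ can be chosen within its homotopy class so that*
$$\mu_E(\rho\sigma)\le9^d\mu_{E'}(\sigma)+\varepsilon|\sigma| .$$

*Proof.* **Construction.** Let $P_i'$ be a copy of $F$, triangulated with $P_i$ as a subcomplex. Let $Q_i$ be the union of $P_i$ and the 1-skeleton of $P_i'$. Since $(F,P_i)$ is 1-connected, the identification $P'_i\to F$ is homotopic rel $P_i$ to a map $\kappa_i$ with $\kappa_i(Q_i)\subset P_i$.

Put
$$A_i=(P_i\times\partial D)\cup(P_i'\times*)\subset P_i'\times\partial D,\qquad A=\bigsqcup_i A_i .$$
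Define $k:A\to F$ to be the inclusion on $P_i\times\partial D$ and $\kappa_i$ on $P_i'\times*$. Let $Z$ be a simplicial mapping cylinder of $k$. It contains disjoint copies of $A$ and $F$, and has a PL retraction $\bar k:Z\to F$ that extends $k$ and is a homotopy equivalence. Set
$$F'=Z\cup_A\bigsqcup_i(P_i'\times\partial D),\qquad E'=F'\cup\bigsqcup_i(P_i'\times D).$$
Then $\dim F'\le d+n$.

**Depth.** The pair $(P_i'\times\partial D,A_i)$ is the product of the pairs $(P_i',P_i)$ and $(\partial D,*)$. Up to homotopy, its relative cells have dimension at least $(c+1)+(n-1)$. So $(F',Z)$ is $(c+1)$-connected, and $F'$ is simply connected. The inclusion $P_i'\times*\to Z$ is a homotopy equivalence, because its composite with $\bar k$ is $\kappa_i$. Thus $E'$ has depth $c+1$.

**Homotopy type.** The polyhedron $E'$ deformation retracts to $E_0=Z\cup\bigsqcup(P_i\times D)$. Define $\rho_0:E_0\to E$ to be $\bar k$ on $Z$ and the identity on each $P_i\times D$. By the gluing lemma, $\rho_0$ is a homotopy equivalence.

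All extensions $\rho:E'\to E$ of $\rho_0$ are therefore homotopic to one another and are homotopy equivalences. They satisfy $q_E\rho\simeq q_{E'}$, since the two maps agree on $E_0$ after $O$ is collapsed.

**Volume.** Choose the extension on $P_i'\times D$ as follows. First retract onto $(Q_i\times D)\cup(P_i'\times*)$ using Corollary 3. Then apply
$$\kappa_i\times\mathrm{id}:Q_i\times D\to P_i\times D\qquad\text{and}\qquad\kappa_i:P_i'\times*\to F .$$
These maps agree on $Q_i\times *$, and the composite agrees with $\rho_0$ where both are defined.

For $\sigma$ in $P_i'\times D$ we have $\mu_E(\rho\sigma)=|\pi r\sigma|$, where $r$ is the retraction. For $\sigma$ in $Z$ we have $\mu_E(\rho\sigma)=0$. The estimate follows. ∎

**Lemma 5.** *Suppose $E$ has depth $m\geq2$. Let $a\in\pi_m(E)$, and let $g:\mathbf S^m\to W_N$ represent $(q_E)_*a$. Then $a$ has a representative $\tilde g$ with $\mu_E(\tilde g\sigma)\le|g\sigma|$.*

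*Proof.* Let $\hat q:\hat E\to W_N$ be the mapping path fibration of $q_E$, so that $E\subset\hat E$ is a homotopy equivalence. Maps into $\hat E$ are only required to be continuous. Put $\hat F=\hat q^{-1}(O)$, and let $\Phi_i$ be the fibre over $*\in D_i$.

Since $O$ is contractible, $\Phi_i\to\hat F$ is a weak equivalence. These spaces are simply connected, because $E$ is simply connected and $W_N$ is 2-connected.

We first show that $(\hat F,F)$ and $(\Phi_i,P_i)$ are $m$-connected. The fibration is fibre-homotopically trivial over each $D_i$. So excision gives compatible isomorphisms
$$H_k(E,F)\cong\bigoplus_iH_{k-n}(P_i),\qquad H_k(\hat E,\hat F)\cong\bigoplus_iH_{k-n}(\Phi_i).$$

Let $j\le m$, and suppose that $F\to\hat F$ is a homology isomorphism in degrees below $j$. By the depth hypothesis, so is $P_i\to\Phi_i$. Hence $H_k(E,F)\to H_k(\hat E,\hat F)$ is an isomorphism for $k=j$ and $k=j+1$. The five lemma gives $H_j(F)\cong H_j(\hat F)$.

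By induction and the relative Hurewicz theorem, $(\hat F,F)$ is $m$-connected. Hence so are $(\hat F,P_i)$ and $(\Phi_i,P_i)$.

Now lift $g$ to a map $\hat g:\mathbf S^m\to\hat E$ representing $a$. Put $T_i=g^{-1}(D_i)$ and $R=g^{-1}(O)$. The $T_i$ are disjoint polyhedra of dimension at most $m$.

Over $D_i$, the tube $P_i\times D$ is a subfibration of $\hat E$ with $m$-connected fibre pair. So $\hat g|T_i$ can be deformed, through lifts of $g$, to a map of the form
$$(v_i,g):T_i\to P_i\times D .$$
We may take $v_i$ to be PL.

On $R\cap T_i$ this deformation stays in $\hat F$. Extend it to a deformation of $\hat g|R$ within $\hat F$. The resulting map sends $R\cap\bigcup T_i$ into $F$. Since $(\hat F,F)$ is $m$-connected, we can deform it on $R$, rel $R\cap\bigcup T_i$, to a PL map into $F$.

The final map $\tilde g$ sends $R$ into $F$ and satisfies $\pi\tilde g=g$ on each $T_i$. The estimate follows. ∎

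**Proposition 6.** *Let $E$ be a tubed polyhedron with $\dim F\le d$, and let $a\in\pi_m(E)$ with $m\geq2$. For every $\varepsilon>0$, the class $a$ has a representative $f$ with*
$$\mu_E(f\sigma)\le\big(C\,\|(q_E)_*a\|+\varepsilon\big)\,|\sigma| .$$
*The constant $C=C(d,m,n)$ does not depend on $E$ or $N$.*

*Proof.* Apply Lemma 4 repeatedly to obtain homotopy equivalences $E_m\to\dots\to E_1=E$, where $E_c$ has depth $c$. All dimensions are bounded in terms of $d,m,n$.

Apply Lemma 5 to the class in $\pi_m(E_m)$ corresponding to $a$, with $\operatorname{Dil}g$ close to $\|(q_E)_*a\|$. Then compose with the maps $E_{c+1}\to E_c$, choosing their errors successively as in (1). ∎

## 5. Proof of Theorem A

Let $\iota_1,\dots,\iota_r$ be the standard generators of $\pi_n(W_r)$. Let $\nabla:W_r\to W_{rN}$ be the pinch map, which sends $\iota_j$ to $\iota_{j,1}+\dots+\iota_{j,N}$.

**Lemma 7.** *If $N=b^n$ for an integer $b\geq1$, and $a\in\pi_m(W_r)$, then*
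$$\|a\|\le C(m,n)\,N^{-1}\,\|\nabla_*a\| .$$

*Proof.* Divide each top face of $W_r$ into $N$ equal cubes. Take the concentric cubes of half the size as tubes, identified with $D$ by similarities, with each $P_i$ a point. Since $n\ge3$, the complement $F$ of their interiors is simply connected. This makes $W_r$ a tubed polyhedron $E$ with $q_E\simeq\nabla$.

Define $\Psi:W_r\to W_r$ in two steps. First expand each tube over its grid cube, retracting the surrounding shell to the boundary of that cube. Then apply on each sphere a fixed degree-one map that sends the complement of the top face to the base point.

The map $\Psi$ is homotopic to the identity, and $\dim\Psi(F)<n$. Consequently $|\Psi\sigma|\le C(n)N^{-1}\mu_E(\sigma)$. Compose $\Psi$ with the maps given by Proposition 6. ∎

**Lemma 8.** *If $x\in\pi_l(W_r)$ with $l\ge2$ and $\|x\|=0$, then the Whitehead product satisfies $\|[x,\iota_j]\|=0$.*

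*Proof.* Let $E=\mathbf S^l\vee\mathbf S^n$, with the top face of the second sphere as its only tube. The map $q_E$ kills the Whitehead product of the two inclusions. By Proposition 6, this product has a representative $f$ with $\mu_E(f\sigma)\le\varepsilon|\sigma|$.

Define $k:E\to W_r$ as follows. On the first sphere, use a based representative of $x$ with dilation at most $\varepsilon'$. On the second, use a fixed representative of $\iota_j$ that is constant outside the top face. Then
$$|k\sigma|\le C\mu_E(\sigma)+\varepsilon'|\sigma| .$$
So $kf$ represents $[x,\iota_j]$ and has dilation at most $C\varepsilon+\varepsilon'\operatorname{Dil}f$. This can be made arbitrarily small. ∎

We now use Hilton's theorem [H]. It says that the maps $\beta\mapsto w\circ\beta$ give an isomorphism
$$\bigoplus_w\pi_m\big(S^{j(w)(n-1)+1}\big)\cong\pi_m(W_r).$$
Here $w$ ranges over the basic iterated Whitehead products of $\iota_1,\dots,\iota_r$, and $j(w)$ is the number of factors of $w$.

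For $a\in\pi_m(W_r)$ and $A\subset\{1,\dots,r\}$, let $a_A$ be the sum of the terms of $a$ in which $w$ involves exactly the generators indexed by $A$. Then $a=\sum_Aa_A$. If $\mathrm{pr}_A:W_r\to W_r$ collapses the spheres outside $A$, then
$$(\mathrm{pr}_A)_*a=\sum_{A'\subset A}a_{A'} . \tag{3}$$

Call $a$ *Brunnian* if $a=a_{\{1,\dots,r\}}$. Equivalently, collapsing any one sphere kills $a$. If $a$ is torsion, then each $a_A$ comes from a Brunnian torsion class in the subwedge indexed by $A$.

**Proposition 9.** *Every torsion class $a\in\pi_m(W_r)$ has $\|a\|=0$.*

*Proof.* We use induction on $m$, for all $r$ at once. For $m\le n$ there is no torsion. Fix $m>n$. By Lemma 1(a), it suffices to treat Brunnian torsion classes.

**Case 1: $rn\ge m$.** Consider a non-zero term $w\circ\beta$ of $a$. Put $j=j(w)\ge r$ and $s=m-j(n-1)-1$. Since $\beta$ is non-zero and torsion, $s\ge1$. Since $m\le jn$, we have $s\le j-1$. In particular $j\ge2$. Using $n\geq3$, we get
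$$e:=(j-1)(n-1)\ge2s\ge s+1 .$$

The class $\beta$ lies in $\pi_{e+n+s}(S^{e+n})$. By the Freudenthal theorem, $\beta=\Sigma^n\gamma$ for some $\gamma\in\pi_{e+s}(S^e)$. The class $\Sigma\gamma$ lies in the stable range and has positive stem, so it is torsion.

By the Jacobi identity, $w$ is an integer combination of products $[w',\iota_i]$ with $w'\in\pi_{e+1}(W_r)$. Precomposition with the suspension $\beta$ is additive. Naturality of the Whitehead product gives
$$[w',\iota_i]\circ\Sigma^n\gamma=\pm[\,w'\circ\Sigma\gamma,\ \iota_i\,].$$

The class $w'\circ\Sigma\gamma\in\pi_{m-n+1}(W_r)$ is torsion, so $\|w'\circ\Sigma\gamma\|=0$ by induction on $m$. Lemmas 8 and 1(a) now give $\|a\|=0$.

**Case 2: $rn<m$.** We use downward induction on $r$, starting from Case 1. So assume the result for Brunnian torsion classes in $\pi_m(W_{r'})$ for all $r'>r$.

Put $x=\nabla_*a\in\pi_m(W_{rN})$. The spheres of $W_{rN}$ form $r$ groups of $N$. The components $x_A$ are of three kinds.

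* Suppose $A$ misses one of the groups. Then $\mathrm{pr}_A\nabla$ is null-homotopic on one sphere of $W_r$, so it kills $a$. By (3) and the directness of Hilton's sum, $x_A=0$.
* Suppose $A$ contains exactly one sphere from each group. By (3) and the previous item, $x_A=(\mathrm{pr}_A\nabla)_*a$. The map $\mathrm{pr}_A\nabla$ is homotopic to an isometric inclusion, so $\|x_A\|\le\|a\|$. There are $N^r$ such sets $A$.
* In every other case $|A|>r$, so $\|x_A\|=0$ by the downward induction.

Apply Lemma 1(a) to the $N^r$ terms of the second kind. Apply it once more to add the sum of all the remaining terms, which has norm zero. This gives
$$\|x\|\le CN^{rn/m}\|a\| .$$
By Lemma 7,
$$\|a\|\le C'N^{rn/m-1}\|a\|,$$
with $C'$ independent of $N$. The exponent is negative and $\|a\|$ is finite. Taking $N$ large gives $\|a\|=0$. ∎

*Proof of Theorem A.* Proposition 9 with $r=1$, together with Lemma 1(b), shows that every torsion class lies in $V_n\pi_m(S^n)$.

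Conversely, by Serre's theorem, a class of infinite order has non-zero degree or non-zero Hopf invariant. For a map with $n$-dilation $\lambda$, these invariants are bounded in absolute value by $\lambda$ and $C\lambda^2$ respectively [G1, §2]. So such a class does not lie in $V_n$. ∎

## 6. Three-dilation for every target sphere

Write $S^n=S^2\wedge S^{n-2}=(\mathbb R^2\times\mathbb R^{n-2})\cup\{\infty\}$. Call a continuous map into $S^n$ *thin* if its image lies in $S^2\wedge T$ for some finite based subset $T\subset S^{n-2}$.

**Lemma 10.** *Let $f:\mathbb R^l\times\mathbb R^s\to S^n$ be continuous and equal to $\infty$ outside $(0,1)^{l+s}$. Suppose that $f(\cdot,x)$ is thin for every $x\in\mathbb R^s$, and that $l>2s\geq2$. Then $[f]\in V_3\pi_{l+s}(S^n)$.*

*Proof.* On the open set $f^{-1}(\mathbb R^n)$, the $\mathbb R^{n-2}$-component of $f(u,x)$ is locally independent of $u$. Indeed, for fixed $x$ it is continuous and takes finitely many values.

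Mollify $f$ near the compact set $\{|f|\le3\}$ to obtain $\tilde f$ with $|\tilde f-f|<1$ there. Mollification preserves this independence, so $\partial_u\tilde f$ has rank at most 2.

Compose $\tilde f$ with a smooth degree-one map $\mathbb R^n\to S^n$ that sends the complement of the unit ball to the base point. Extend by the base point outside $\{|f|\le3\}$. We obtain a smooth map $H\simeq f$, supported in the unit cube, with $\operatorname{rank}\partial_uH\le2$.

Now use Guth's rescaling [G1, proof of Proposition 1]. On the box
$$R_\varepsilon=[0,\varepsilon]^l\times[0,\varepsilon^{-l/s}]^s,$$
consider the map $H(u/\varepsilon,\varepsilon^{l/s}x)$. The $3\times3$ minors of its derivative with three $u$-columns vanish. All the other $3\times 3$ minors are $O(\varepsilon^{-2+l/s})$, which tends to zero with $\varepsilon$.

As in [G1], the box $R_\varepsilon$ embeds in the unit sphere $S^{l+s}$, with the derivative of the embedding and its inverse bounded independently of $\varepsilon$. To see this, note that the box has volume one, and fold a long side back and forth across a short side, at most $l+s$ times. Transfer the map by this embedding and extend it by the base point. ∎

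To produce families of thin maps, we use the following case of the Bousfield–Friedlander theorem [BF, Theorem B.4].

> **(BF)** Suppose a commutative square of bisimplicial sets is homotopy cartesian in each simplicial degree. Suppose also that its three corners other than the initial one are connected in each degree. Then its realization is homotopy cartesian.

**Lemma 11.** *Under the hypotheses of Theorem B(1), the map $g:Y\wedge S^s\to S^n$ is homotopic to a based map $g'$ such that $g'(\cdot,x):Y\to S^n$ is thin for every $x\in S^s$.*

*Proof.* Let $T_\bullet=\Delta[n-2]/\partial\Delta[n-2]$, a based simplicial set that is finite in each degree. Put $X_i=S^2\wedge T_i$. Then $|X_\bullet|=S^n$.

For $j\ge1$, let $X_i^j$ be the simplicial set of singular simplices of $X_i$ whose $j$-skeleton maps to the base point. This is a functorial $j$-connected cover. Each $X_i$ is simply connected, so $|X^1_\bullet|\to S^n$ is a homotopy equivalence.

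For $j\ge2$ there are natural fibre sequences
$$X_i^j\to X_i^{j-1}\to K(\pi_jX_i,j),$$
where the last term is the standard simplicial abelian group. By (BF), they realize to a fibre sequence
$$|X^j_\bullet|\to|X^{j-1}_\bullet|\to K_j .$$

The space $K_j$ is the realization of a connected simplicial abelian group, so it is weakly equivalent to a product of Eilenberg–Mac Lane spaces. Hence any based map to $|X_\bullet^{j-1}|$ lifts up to homotopy to $|X_\bullet^j|$ after precomposition with a cohomologically trivial map. Starting from $g_0$ and applying this to $u_1,\dots,u_{d-2}$ in turn, we lift $g$ to $|X_\bullet^{d-1}|$.

Next consider the natural map
$$\big|\,[i]\mapsto\operatorname{Sing}\operatorname{Map}_*(Y,|X_i^{d-1}|)\,\big|\longrightarrow\operatorname{Map}_*(Y,|X_\bullet^{d-1}|). \tag{4}$$
We show that it is a weak equivalence, by induction over the skeleta of $Y$.

For $k\le d$, the space of based maps out of $Y^{(k)}$ is a homotopy pullback. The other three corners are the space of based maps out of $Y^{(k-1)}$, the space of free maps out of a finite union of $k$-discs, and the space of free maps out of their boundaries. (For $k=0$, take $Y^{(-1)}$ to be the base point.) These three spaces are connected when the target is $(d-1)$-connected, so (BF) applies.

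The comparison map is an equivalence for the discs, since they are contractible. It is an equivalence for the other two corners by induction on dimension, after adding a disjoint base point to the union of boundaries. This proves that (4) is a weak equivalence.

The adjoint $S^s\to\operatorname{Map}_*(Y,|X_\bullet^{d-1}|)$ of our lift therefore factors, up to based homotopy, through the left side of (4). Any point of the left side determines a map of the form
$$Y\to S^2\wedge T_i\to S^2\wedge|T_\bullet| .$$
The second arrow is induced by evaluating the simplices in $T_i$ at a single point of the standard $i$-simplex. Since $T_i$ is finite, this map is thin. ∎

*Proof of Theorem B.* For (1), take $g'$ from Lemma 11 and apply Lemma 10 to $f(u,x)=g'(c(u),x)$.

For (2), note that $v^{d+1}$ is cohomologically trivial. Its source has reduced cohomology only in degrees above $d$, and its target has none there. Its suspensions are also cohomologically trivial.

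Put $t_0=d(d+1)$ and $s'=s+t_0e$. Then
$$g_1=g\circ\Sigma^sv^{t_0}:\Sigma^{s'}Y\to S^n$$
satisfies the hypothesis of (1). For $t\ge t_0$, the class in question is $\pm g_1\circ\Sigma^{s'}c_t$, where
$$c_t=v^{t-t_0}\circ\Sigma^{(t-t_0)e}c\in\pi_{l+(t-t_0)e}(Y).$$
So (1) applies as soon as $l+(t-t_0)e>2s'$. ∎

### Proof of Corollary C

We recall the definition of the $v_1$-periodic groups; see [D]. Let $M^{i+1}(p^k)=S^i\cup_{p^k}e^{i+1}$. The group $v_1^{-1}\pi_{m+1}(S^n;\mathbb Z/p^k)$ is the colimit over $t$ of
$$[M^{m+1+te}(p^k),S^n]$$
along the suspensions of an Adams self-map, of degree $e=e(p,k)$.

The group $v_1^{-1}\pi_m(S^n;p)$ is the colimit of these groups over $k$. This second colimit is taken along the maps $M(p^{k+1})\to M(p^k)$ of degree $1$ on the bottom cell and degree $p$ on the top cell. The image of its $k$-th term is the subgroup annihilated by $p^k$.

We use the following results of Mahowald [M] and Thompson [T]; see [D], in particular Theorem 4.2.

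* **(F1)** All these groups are finite. For fixed $n$ and $p$, one power of $p$ annihilates $v_1^{-1}\pi_m(S^n;p)$ for all $m$.
* **(F2)** Let $p$ be odd, and let $i=2(p-1)a-1$ or $i=2(p-1)a-2$. Then $v_1^{-1}\pi_{2h+1+i}(S^{2h+1};p)$ is cyclic of order $p^{\min(h,\,1+\nu_p(a))}$.
* **(F3)** If $n\equiv3,5\pmod8$ and $i\equiv0,1\pmod4$, then $v_1^{-1}\pi_{n+i}(S^n;2)\ne0$.

Fix a power $p^k$ as in (F1). Let $H_m\subset[M^{m+1}(p^k),S^n]$ be the subgroup of classes whose restriction to the bottom cell lies in $V_3\pi_m(S^n)$.

Up to periodicity, the groups $v_1^{-1}\pi_{m+1}(S^n;\mathbb Z/p^k)$ have only finitely many elements in total. Apply Theorem B(2) to a representative of each, taking $Y$ to be a Moore space, $v$ the Adams map and $c$ the bottom cell. It follows that
$$H_m\to v_1^{-1}\pi_m(S^n;p)$$
is onto for all large $m$.

Suppose $m\geq 2n$ and $\gamma\in H_m$ is null on the bottom cell. Then $\gamma$ factors through a class in the finite group $\pi_{m+1}(S^n)$, and this class may be taken to be $p$-primary. Each step of the colimit over $k$ multiplies it by $p$. So $\gamma$ maps to zero in $v_1^{-1}\pi_m(S^n;p)$.

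Thus, for large $m$, the group $v_1^{-1}\pi_m(S^n;p)$ is a quotient of a subgroup of $V_3\pi_m(S^n)$. A subquotient of a finite abelian group is isomorphic to a subgroup of it. This proves the first assertion.

For odd $n$, statement (1) follows from (F2), and statement (2) follows from (F2) with $p=3$. For even $n$, use in addition Serre's splitting $\Omega S^n\simeq S^{n-1}\times\Omega S^{2n-1}$ at odd primes. Statement (3) follows from (2) and (F3), using $\Omega S^4\simeq S^3\times\Omega S^7$ when $n=4$. ∎
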